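# Global stability of two-dimensional MHD channel flows at all Reynolds numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study viscous, resistive, incompressible magnetohydrodynamic (MHD) flow through a smooth periodic plane channel of arbitrary shape, with no-slip, perfectly conducting walls. Suppose that the fluid flux is a sufficiently small multiple of the magnetic flux. We prove that at every Reynolds number there is exactly one steady flow, and that it attracts all weak solutions exponentially. The threshold depends only on the channel and on the magnetic Prandtl number. As the dissipation vanishes, the steady flow converges in $H^1$ to a field-aligned ideal flow. For plane Poiseuille flow the threshold is explicit, and its order is optimal when the magnetic Prandtl number is at most one.

## 1. Introduction

### 1.1. Formulation of the problem

Let $\Omega\subset(\mathbb R/L\mathbb Z)\times\mathbb R$ be the region between two disjoint smooth simple curves, $\Gamma_0$ below and $\Gamma_1$ above, each winding once around the cylinder. We consider

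$$
\begin{cases}
\partial_tu+u\cdot\nabla u-b\cdot\nabla b+\nabla P=\nu\Delta u+\Pi(t)e_1,\\
\partial_tb+u\cdot\nabla b-b\cdot\nabla u=\kappa\Delta b,\qquad \operatorname{div}u=\operatorname{div}b=0,\\
u=0,\quad b\cdot n=0,\quad \operatorname{curl}b=0\quad\text{on }\partial\Omega .
\end{cases}\tag{1.1}
$$

The mean pressure gradient $\Pi(t)$ is the multiplier that keeps the fluid flux through the channel equal to a given number $Q$. The magnetic flux is conserved, and we normalise it to $1$. Thus $|Q|$ is an Alfvén number, $|Q|/\nu$ is a Reynolds number, and $\mathrm{Pm}=\nu/\kappa$ is the magnetic Prandtl number. We also write $r=\kappa/\nu$.

Put $\nabla^\perp=(\partial_y,-\partial_x)$ and $\{f,g\}=\nabla^\perp f\cdot\nabla g$. With $u=\nabla^\perp\phi$, $b=\nabla^\perp\psi$, $\omega=\Delta\phi$ and $j=\Delta\psi$, the problem becomes

$$
\omega_t+\{\phi,\omega\}=\{\psi,j\}+\nu\Delta\omega,\qquad \psi_t+\{\phi,\psi\}=\kappa j,\tag{1.2}
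$$

$$
(\phi,\psi)|_{\Gamma_0}=(0,0),\qquad(\phi,\psi)|_{\Gamma_1}=(Q,1),\qquad\nabla\phi|_{\partial\Omega}=0.\tag{1.3}
$$

For solenoidal $L^2$ data that are tangent to the walls and have these fluxes, there is a unique global weak solution. It is continuous in time with values in $L^2$ and smooth for $t>0$. This is the classical two-dimensional theory [18], applied after subtracting fixed smooth fields that carry the fluxes.

Our question is the following. *Can a magnetic field along the channel force every solution to become laminar, with a field strength that does not grow with the Reynolds number?*

### 1.2. Review of known works

The linear stability of Poiseuille flow in a parallel field goes back to Stuart [19], Velikhov [20] and Hunt [12]. For disturbances of finite size the standard tool is the energy method. A uniform parallel field drops out of the energy identity, so this method covers only a bounded range of Reynolds numbers. Going beyond the energy limit is difficult even without a field; see the computer-assisted result [7] for two-dimensional Couette flow.

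The nonlinear results at high Reynolds number known to us treat small disturbances. For Couette flow in a homogeneous field, without walls, Liss [13] and Dolce [5] obtain stability for data bounded by a power of the viscosity. For arbitrary solutions, the background method bounds the dissipation [3, 1], but the bounds do not vanish with the viscosity. Gallet and Doering [9] show that a strong field makes quasi-static MHD flows two-dimensional, with a threshold that depends on the Reynolds number.

For the vanishing dissipation limit with no-slip walls, Liu, Xie and Yang [14] treat well-prepared data in the half plane for a short time. Conditional criteria of Kato type are given in [17]. Steady solutions near a prescribed expansion are constructed in [4] over a short moving plate, and in [15] near shear flows. For the Navier–Stokes equations, Prandtl–Batchelor flows near rigid rotation are constructed in [6]. These steady results do not exclude other solutions far from the expansion.

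To our knowledge, the question above has been open even for the straight channel.

### 1.3. Main results

Given a steady solution $(u_s,b_s)$, write

$$
E(t)=\tfrac12\|u(t)-u_s\|^2+\tfrac12\|b(t)-b_s\|^2 .
$$

**Theorem 1.1.** *Fix $\Omega$ and $r>0$. There are $Q_0,c,C>0$, depending only on $\Omega$ and $r$, such that the following holds for $|Q|\le Q_0$ and every $\nu>0$, with $\kappa=r\nu$.*

*(i) Problem (1.2)–(1.3) has exactly one steady solution $(u_s,b_s)$.*

*(ii) Every weak solution satisfies*

$$
E(t)\le3e^{-c\nu(t-t_0)}E(t_0)\quad(t\ge t_0),\qquad
\nu\int_{t_0}^\infty\|(u-u_s,b-b_s)\|_{H^1}^2\,dt\le CE(t_0),\tag{1.4}
$$

*where $t_0=C\kappa^{-1}\log(2+\|\psi(0)\|)$. If $-\frac18\le\psi(0)\le\frac98$, one can take $t_0=0$, however large $u(0)$ is.*

*(iii) There is a steady ideal MHD flow $(u_e,b_e)$, independent of $\nu$ and with $u_e$ parallel to $b_e$, such that*

$$
\|u_s-u_e\|_{H^1}+\|b_s-b_e\|_{H^1}\le C\nu^{3/4}\qquad(0<\nu\le1).\tag{1.5}
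$$

Parts (ii) and (iii) immediately give the infinite-time inviscid limit and rule out anomalous dissipation. Let $\omega_e$ and $j_e$ be the vorticity and current of the ideal flow.

**Corollary 1.1.** *Under the same assumptions, for $\nu\le1$ every weak solution satisfies*

$$
\limsup_{t\to\infty}\|(u,b)(t)-(u_e,b_e)\|\le C\nu^{3/4},
$$

$$
\lim_{T\to\infty}\frac1T\int_0^T\big(\nu\|\omega\|^2+\kappa\|j\|^2\big)dt=\nu\big(\|\omega_e\|^2+r\|j_e\|^2+O(\nu^{3/4})\big).
$$

In the straight channel the threshold is explicit.

**Theorem 1.2.** *Let $\Omega=(\mathbb R/L\mathbb Z)\times(0,1)$, $u_s=6Qy(1-y)e_1$ and $b_s=e_1$. Let $A=\frac32|Q|$ be the centreline speed.*

*(i) If*

$$
A\le\frac{3\sqrt{\mathrm{Pm}}}{2(1+18\,\mathrm{Pm})},\tag{1.6}
$$

*then for all $\nu,L>0$ every weak solution satisfies $E(t)\le3e^{-2\min(\nu,\kappa)(t-t_0)}E(t_0)$ for $t\ge t_0$, with $t_0$ as above.*

*(ii) There are absolute constants $C_1,R_1,L_1$ such that the flow is linearly unstable whenever $A\ge C_1\sqrt{\mathrm{Pm}}$, $A/\nu=R_1$ and $L=L_1$.*

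**Remark 1.1.** For $\mathrm{Pm}\le1$, the critical Alfvén number for stability at all Reynolds numbers and all periods therefore lies between $\frac3{38}\sqrt{\mathrm{Pm}}$ and $C_1\sqrt{\mathrm{Pm}}$. We do not know the optimal order for large $\mathrm{Pm}$. The proofs are two-dimensional, and they require the walls to be at rest.

### 1.4. Main ideas and outline of the proof

(i) We start from the key observation of Ding, Ji and Lin [4]. Integrating the steady ideal induction equation shows that the two fields are proportional, with a factor $k$ that is constant along streamlines. The system then reduces to one elliptic equation with coefficient $1-k^2$. They use this to construct an outer corrector when the magnetic field is weak. We use it when the field is strong, and we apply it to the unknown solution itself. That is, we compare $u$ with $K'(\psi)b$, where $\psi$ is the actual flux function. This field is solenoidal and exactly aligned, and it vanishes on the walls if $K'(0)=K'(1)=0$.

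(ii) Testing with $u-K'(\psi)b$ gives the evolution of the classical energy–Casimir functional of ideal MHD [2, 11, 21]. Functionals of Arnold type have also been used for viscous vortices [8]. Here every remaining term carries a factor $\nu$ or $\kappa$. The only superquadratic one is absorbed by the dissipation, thanks to the maximum principle for $\psi$. This proves Theorem 1.2(i).

(iii) In a curved channel the steady flow is not exactly aligned, and its misalignment must be a small multiple of $\nu$. We first select an ideal flow by solvability conditions of Prandtl–Batchelor type and prove (1.5). That rate is not enough. We then adjust the profiles in the functional to the viscous steady flow, and gain the missing power by interpolation.

Section 2 constructs the approximate solution, and Section 3 proves Theorem 1.1. Appendix A contains the bound on $\psi$, and Appendix B proves Theorem 1.2.

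**Notation.** We write $\|\cdot\|_p$ for the $L^p(\Omega)$ norm, $\|\cdot\|=\|\cdot\|_2$ and $\int=\int_\Omega$. We set $H^{-2}=(H_0^2)'$ and $W^{-1,5/2}=(W_0^{1,5/3})'$. Constants depend only on $\Omega$ and $r$ unless stated otherwise. A pair $(K,F)$ of functions on $\mathbb R$ is *admissible* if

$$
K(0)=0,\quad K(1)=Q,\quad K'(0)=K'(1)=0,\qquad |K,F|:=\|K'\|_{W^{2,\infty}}+\|F\|_{W^{1,\infty}}<\infty .
$$

## 2. The approximate solution

### 2.1. The leading order ideal flow

Write $\omega_e=\Delta\phi_e$ and $j_e=\Delta\psi_e$. Any solution of

$$
\phi_e=K_e(\psi_e),\qquad j_e=K_e'(\psi_e)\,\omega_e+F_e(\psi_e)\tag{2.1}
$$

is a steady solution of (1.2) with $\nu=\kappa=0$. The next proposition selects the two profiles.

**Proposition 2.1.** *For $|Q|$ small there are an admissible pair $(K_e,F_e)$ and a function $\psi_e\in C^6(\overline\Omega)$ satisfying (1.3) and (2.1), with*

$$
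\|\psi_e\|_{C^6}\le C,\qquad|\nabla\psi_e|\ge c,\qquad|K_e,F_e|+\|\omega_e\|_{C^4}+\|j_e\|_{C^4}\le C|Q|.
$$

*Moreover $0\le\psi_e\le1$, $j_e=0$ on $\partial\Omega$, and for all $f\in C_c^\infty(0,1)$,*

$$
\int f(\psi_e)\,j_e=0,\qquad\int\omega_e\big(\Delta [f(\psi_e)]+rf'(\psi_e)j_e\big)=0.\tag{2.2}
$$

*Proof.* Let $\eta$ be harmonic with $\eta=i$ on $\Gamma_i$, and let $\nabla\xi=\nabla^\perp\eta$. Since $\Omega$ is smooth and doubly connected, $(\xi,\eta)$ is a smooth conformal diffeomorphism of $\overline\Omega$ onto $(\mathbb R/\ell\mathbb Z)\times[0,1]$ for some $\ell>0$. Regard $\mu=|\nabla\eta|^2>0$ as a function of $(\xi,\eta)$.

We describe the level curve $\psi_e=s$ as a graph $\eta=Y(\xi,s)$, with $Y(\xi,0)=0$ and $Y(\xi,1)=1$. In the coordinates $(\xi,s)$, with $\mu=\mu(\xi,Y)$ and $m=Y_s/\mu$,

$$
dx\,dy=m\,d\xi\,ds,\qquad\{\psi_e,f\}=m^{-1}\partial_\xi f,\qquad|\nabla\psi_e|^2=q:=\mu\,\frac{1+Y_\xi^2}{Y_s^2},\tag{2.3}
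$$

$$
\Delta\psi_e=D[Y]:=-\frac1m\Big(Y_{\xi\xi}-\frac{2Y_\xi}{Y_s}Y_{\xi s}+\frac{1+Y_\xi^2}{Y_s^2}Y_{ss}\Big).
$$

Write $\oint f=\int_0^\ell fm\,d\xi$ and $\langle f\rangle=\oint f/\oint1$. For a function $g(s)$ with $g(0)=g(1)=0$ and $\int_0^1g=1$, put

$$
k=Qg,\qquad J=\frac{kk'}{1-k^2}\big(q-\langle q\rangle\big),\qquad W=g'q+gJ .
$$

We solve for $(Y,g,\lambda)\in C^{6,1/2}\times C^{6,1/2}\times\mathbb R$ the system

$$
D[Y]-J=0,\qquad\frac d{ds}\oint qW-(1+r)\oint JW-\lambda=0.\tag{2.4}
$$

Near $Y=s$ and $Q=0$, the left sides depend smoothly on $(Y,g,\lambda,Q)$, with values in $C^{4,1/2}$.

At $Q=0$ the first equation is solved by $Y=s$. The second is then $(pg')'=\lambda$, where $p(s)=\int_0^\ell\mu(\xi,s)\,d\xi>0$. This problem, with its three side conditions, is uniquely solvable. Indeed, for a solution with zero boundary values and zero mean, multiplication by $g$ gives $\int_0^1pg'^2=0$.

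The linearization of (2.4) at this solution is triangular. Its diagonal entries are the Dirichlet operator $-\mu(\partial_\xi^2+\partial_s^2)$ and the operator $(g,\lambda)\mapsto(pg')'-\lambda$ just considered. Both are invertible, so the implicit function theorem solves (2.4) for small $Q$.

Set $K_e(s)=\int_0^sk$ and $F_e=-kk'\langle q\rangle$, extended to $\mathbb R$ with $|K_e,F_e|\le C|Q|$. Then $j_e=J$ and $\omega_e=k'q+kJ=QW$, and the definition of $J$ gives (2.1). We have $J=0$ on the walls because $k$ vanishes there. The first relation in (2.2) is $\langle J\rangle=0$. By (2.4), the second integral in (2.2) equals

$$
Q\int_0^1\Big(f''\oint qW+(1+r)f'\oint JW\Big)ds=-Q\lambda\int_0^1f'=0.\qquad\square
$$

### 2.2. First-order correctors

Let $\mathsf Pf=\langle f\rangle(\psi_e)$ be the average over field lines. Let $\mathsf Tf$ be the solution of

$$
\{\psi_e,\mathsf Tf\}=f-\mathsf Pf,\qquad\mathsf P\mathsf Tf=0 .
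$$

By (2.3), both operators act by integration in $\xi$ at fixed $s$. Hence they are bounded on $L^2$, on $H_0^2$ and on $C^n(\overline\Omega)$ for $n\le4$, uniformly in $Q$. In $L^2$ we have $\mathsf P^*=\mathsf P$ and $\mathsf T^*=-\mathsf T$. So they are also bounded on $H^{-2}$, and

$$
f-\mathsf Pf=\mathsf T\{\psi_e,f\}\qquad(f\in L^2).\tag{2.5}
$$

**Lemma 2.1.** *The functions $\chi_1=-r\mathsf Tj_e$ and $\chi_2=\mathsf T(\{\chi_1,\omega_e\}-\Delta\omega_e)$ satisfy*

$$
\{\psi_e,\chi_1\}=-rj_e,\qquad\{\psi_e,\chi_2\}=\{\chi_1,\omega_e\}-\Delta\omega_e.\tag{2.6}
$$

*Moreover $\|\chi_1\|_{C^2}+\|\chi_2\|_\infty\le C|Q|$, and $\chi_1=0$ on $\partial\Omega$.*

*Proof.* We must check that the right sides of (2.6) have zero average. For the first this is the first relation in (2.2). For the second, integration by parts and (2.2) give

$$
\int f(\psi_e)\big(\{\chi_1,\omega_e\}-\Delta\omega_e\big)=-\int\omega_e\big(rf'(\psi_e)j_e+\Delta[f(\psi_e)]\big)=0 .
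$$

The other statements follow from Proposition 2.1. $\square$

## 3. Proof of the main theorem

### 3.1. The remainder terms

For an admissible pair $(K,F)$, and any $(\phi,\psi)$ satisfying (1.3), define

$$
z=\phi-K(\psi)\in H_0^2,\qquad S=j-K'(\psi)\omega-F(\psi).
$$

These two quantities measure the failure of (2.1). Since $\{\phi,\omega\}=\{z,\omega\}+\{\psi,K'(\psi)\omega\}$, system (1.2) reads

$$
\omega_t=\{\psi,S\}-\{z,\omega\}+\nu\Delta\omega,\qquad\psi_t=\{\psi,z\}+\kappa j.\tag{3.1}
$$

Introduce the form

$$
\mathcal B_{\omega,\psi}(z,S;\zeta,\sigma)=\int S\{\psi,\zeta\}-\sigma\{\psi,z\}-\omega\{z,\zeta\}.
$$

It is linear in $(\omega,\psi)$ and antisymmetric in the pairs $(z,S)$ and $(\zeta,\sigma)$. Testing (3.1) with $(\zeta,\sigma)\in H_0^2\times L^2$ gives

$$
\int\nabla\zeta\cdot\nabla\phi_t-\sigma\psi_t=\mathcal B_{\omega,\psi}(z,S;\zeta,\sigma)-\int\big(\nu\omega\Delta\zeta+\kappa j\sigma\big).\tag{3.2}
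$$

Let $\hat F'=F$. The energy–Casimir functional is

$$
\mathcal H(\phi,\psi)=\int\tfrac12|\nabla\phi|^2+\tfrac12|\nabla\psi|^2+\omega K(\psi)+\hat F(\psi).
$$

By (1.3), its derivative in a direction $(\varphi,\theta)\in H_0^2\times(H^2\cap H_0^1)$ is $\int\nabla z\cdot\nabla\varphi-S\theta$.

Now fix a time-independent state $(\bar\phi,\bar\psi)$ satisfying (1.3), and mark its associated quantities with bars. Write

$$
\varphi=\phi-\bar\phi,\qquad\theta=\psi-\bar\psi,\qquad w=\Delta\varphi,\qquad N=\|w\|+\|\Delta\theta\|,\qquad E=\tfrac12\|\nabla\varphi\|^2+\tfrac12\|\nabla\theta\|^2 .
$$

The quantity $N$ is equivalent to $\|\varphi\|_{H^2}+\|\theta\|_{H^2}$. For a fixed pair $(\zeta_*,\sigma_*)\in H_0^2\times L^2$, set

$$
\mathcal L=\mathcal H(\phi,\psi)-\mathcal H(\bar\phi,\bar\psi)-\int\big(\nabla\zeta_*\cdot\nabla\varphi-\sigma_*\theta\big).
$$

**Lemma 3.1.** *Along a solution, with $\zeta=z-\zeta_*$ and $\sigma=S-\sigma_*$,*

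$$
\frac{d\mathcal L}{dt}=-\int\big(\nu w\Delta\zeta+\kappa\sigma\Delta\theta\big)+\mathcal B_{w,\theta}(\zeta_*,\sigma_*;\zeta,\sigma)+\mathcal R(\zeta,\sigma),\tag{3.3}
$$

*where*

$$
\mathcal R(\zeta,\sigma)=\mathcal B_{\bar\omega,\bar\psi}(\zeta_*,\sigma_*;\zeta,\sigma)-\int\big(\nu\bar\omega\Delta\zeta+\kappa\bar j\sigma\big).
$$

*If $(\bar\phi,\bar\psi)$ is a steady solution and $(\zeta_*,\sigma_*)=(\bar z,\bar S)$, then $\mathcal R=0$.*

*Proof.* The derivative of $\mathcal L$ is the left side of (3.2) for this choice of $(\zeta,\sigma)$. By antisymmetry,

$$
\mathcal B_{\omega,\psi}(z,S;\zeta,\sigma)=\mathcal B_{\omega,\psi}(\zeta_*,\sigma_*;\zeta,\sigma).
$$

Splitting $(\omega,\psi)=(\bar\omega,\bar\psi)+(w,\theta)$ gives (3.3). The last assertion is (3.2) for the steady solution. $\square$

### 3.2. Stability estimates

We measure the misalignment in the norm

$$
[\zeta_*,\sigma_*]=\|\nabla\zeta_*\|_{5/2}+\|\sigma_*\|_{W^{-1,5/2}} .
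$$

**Lemma 3.2.** *Suppose that $\|\bar\omega\|+\|\bar\psi\|_{H^2}\le M$ and $\|\theta\|_\infty\le\frac98$. With constants depending also on $M$, for any function $a$ with $a'\in W^{2,\infty}$,*

$$
\|\Delta[a(\psi)-a(\bar\psi)]\|\le C\|a'\|_{W^{2,\infty}}\|\Delta\theta\|,\tag{3.4}
$$

$$
\|\Delta(z-\bar z)-w\|+\|S-\bar S-\Delta\theta\|\le C|K,F|\,N.\tag{3.5}
$$

*For all $(\zeta,\sigma)\in H_0^2\times L^2$,*

$$
|\mathcal B_{w,\theta}(\zeta_*,\sigma_*;\zeta,\sigma)|\le C[\zeta_*,\sigma_*]\,N\,(\|\Delta\zeta\|+\|\sigma\|).\tag{3.6}
$$

*If $(\zeta_*,\sigma_*)=(\bar z,\bar S)$, then $|\mathcal L-E|\le C|K,F|\,E$.*

*Proof.* The identity $\int|\nabla\theta|^4=-\int\theta\operatorname{div}(|\nabla\theta|^2\nabla\theta)$ gives

$$
\|\nabla\theta\|_4^2\le\|\theta\|_\infty\big(\|\Delta\theta\|+2\|\nabla^2\theta\|\big).\tag{3.7}
$$

Since $\theta$ is bounded, the left side is controlled by the *first* power of $\|\Delta\theta\|$. Next,

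$$
\begin{aligned}
\Delta[a(\psi)-a(\bar\psi)]={}&a'(\psi)\Delta\theta+\big(a'(\psi)-a'(\bar\psi)\big)\bar j+a''(\psi)\big(2\nabla\bar\psi\cdot\nabla\theta+|\nabla\theta|^2\big)\\
&+\big(a''(\psi)-a''(\bar\psi)\big)|\nabla\bar\psi|^2 .
\end{aligned}\tag{3.8}
$$

Thus (3.4) follows from (3.7) and $\|\theta\|_\infty+\|\nabla\theta\|_4\le C\|\Delta\theta\|$. Estimate (3.5) follows from (3.4) and

$$
S-\bar S-\Delta\theta=-K'(\psi)w-\big(K'(\psi)-K'(\bar\psi)\big)\bar\omega-\big(F(\psi)-F(\bar\psi)\big).\tag{3.9}
$$

For (3.6), the two terms containing $\zeta_*$ are bounded by Hölder's inequality with exponents $2,10,\frac52$, together with $H^1\subset L^{10}$. For the term containing $\sigma_*$, note that $\nabla\zeta$ vanishes on the boundary. Hence $\{\theta,\zeta\}\in W_0^{1,5/3}$, with norm at most $C\|\theta\|_{H^2}\|\zeta\|_{H^2}$.

Finally, when $(\zeta_*,\sigma_*)=(\bar z,\bar S)$,

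$$
\begin{aligned}
\mathcal L-E={}&-\int\nabla\varphi\cdot\nabla[K(\psi)-K(\bar\psi)]+\int\bar\omega\big(K(\psi)-K(\bar\psi)-K'(\bar\psi)\theta\big)\\
&+\int\big(\hat F(\psi)-\hat F(\bar\psi)-F(\bar\psi)\theta\big).
\end{aligned}\tag{3.10}
$$

Each term is at most $C|K,F|E$, because $\|\theta\|_4\le C\|\nabla\theta\|$. $\square$

**Proposition 3.1.** *For each $M$ there is $\delta_0>0$ with the following property. Let $(\bar\phi,\bar\psi)$ be a steady solution with $\|\bar\omega\|+\|\bar\psi\|_{H^2}\le M$. Suppose that some admissible pair satisfies*

$$
|K,F|\le\delta_0,\qquad[\bar z,\bar S]\le\delta_0\nu.\tag{3.11}
$$

*Then every weak solution satisfies (1.4) with $(u_s,b_s)=(\bar u,\bar b)$.*

*Proof.* The maximum principle gives $0\le\bar\psi\le1$. By Lemma A.1, $\|\theta(t)\|_\infty\le\frac98$ for $t\ge t_0$. Apply Lemmas 3.1 and 3.2 with $(\zeta_*,\sigma_*)=(\bar z,\bar S)$. For small $\delta_0$ we obtain $\frac12E\le\mathcal L\le\frac32E$ and

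$$
\frac{d\mathcal L}{dt}\le-\nu\big(\|w\|^2+r\|\Delta\theta\|^2\big)+C\delta_0\nu N^2\le-c\nu N^2 .
$$

Since $E\le CN^2$, both estimates in (1.4) follow. $\square$

### 3.3. The steady solutions

Fix a smooth bounded function $K_0$, with bounded derivatives, such that $K_0(0)=0$, $K_0(1)=1$ and $K_0'(0)=K_0'(1)=0$.

**Lemma 3.3.** *For $|Q|$ small and every $\nu>0$ there is a steady solution. Every steady solution satisfies $\|\omega_s\|+\|j_s\|\le C|Q|$.*

*Proof.* Use the pair $(QK_0,0)$. For a steady solution, (3.2) with $(\zeta,\sigma)=(z,S)$ gives

$$
\int\omega_s\Delta z+rj_sS=0 .
$$

Since $0\le\psi_s\le1$, we may apply (3.4) with $\bar\psi=\eta$. This gives $\|\Delta z-\omega_s\|\le C|Q|(1+\|j_s\|)$. Also $\|S-j_s\|\le C|Q|\|\omega_s\|$. Hence

$$
\|\omega_s\|^2+r\|j_s\|^2\le C|Q|\,\|\omega_s\|\,(1+\|j_s\|),
$$

which proves the bound.

For existence, consider

$$
\nu\Delta^2\phi=\tau\big(\{\phi,\omega\}-\{\psi,j\}\big),\qquad\kappa\Delta\psi=\tau\{\phi,\psi\},\qquad0\le\tau\le1,
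$$

with (1.3). The right sides are continuous from $W^{1,4}\times W^{1,4}$ to $H^{-2}\times L^2$, so the associated solution map is compact on $H^2\times H^2$. For $\tau>0$ this is the steady problem with coefficients $\nu/\tau$ and $\kappa/\tau$, to which the bound applies. The Leray–Schauder theorem gives a solution at $\tau=1$. It is smooth by elliptic regularity. $\square$

From now on, $M$ is a fixed bound valid for all these steady solutions and for the ideal flow.

**Proposition 3.2.** *For $|Q|$ small and $\nu\le1$, every steady solution satisfies (1.5), with $u_e=\nabla^\perp\phi_e$ and $b_e=\nabla^\perp\psi_e$.*

*Proof.* Use the pair $(K_e,F_e)$ and the reference state $(\phi_e,\psi_e)$, so that $\bar z=\bar S=0$.

The corrector $\chi_1$ need not belong to $H_0^2$, so we cut it off. Put $d=\nu^{1/2}$. Let $\beta=\beta_d(\psi_e)$, where $\beta_d$ equals $1$ near $0$ and $1$, vanishes at distance greater than $d$ from these points, and satisfies $|\beta_d^{(n)}|\le Cd^{-n}$. Set

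$$
\zeta_*=\nu(1-\beta)\chi_1,\qquad\sigma_*=\nu\chi_2 .
$$

Since $\chi_1$ and $j_e$ vanish on the boundary,

$$
[\zeta_*,\sigma_*]\le C|Q|\nu,\qquad\|\Delta\zeta_*\|+\|\sigma_*\|\le C\nu^{3/4},\qquad\|\beta\chi_1\|+\|\beta j_e\|\le C\nu^{3/4}.
$$

Integrating by parts and using (2.6) and $\{\psi_e,\beta\}=0$, we find

$$
\begin{aligned}
\mathcal R(\zeta,\sigma)&=-\int\sigma\big(\{\psi_e,\zeta_*\}+\kappa j_e\big)-\int\zeta\big(\{\psi_e,\sigma_*\}-\{\zeta_*,\omega_e\}+\nu\Delta\omega_e\big)\\
&=-\kappa\int\sigma\beta j_e-\nu\int\zeta\{\beta\chi_1,\omega_e\}.
\end{aligned}
$$

One more integration by parts in the last term yields

$$
|\mathcal R(\zeta,\sigma)|\le C\nu^{7/4}(\|\Delta\zeta\|+\|\sigma\|).
$$

Now apply (3.3) to the steady solution, for which the left side vanishes. By (3.5),

$$
\|\Delta\zeta-w\|+\|\sigma-\Delta\theta\|\le C\big(|Q|N+\nu^{3/4}\big).
$$

Dividing (3.3) by $\nu$ and using (3.6), we obtain

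$$
\|w\|^2+r\|\Delta\theta\|^2\le C\big(|Q|N+\nu^{3/4}\big)\big(N+\nu^{3/4}\big).
$$

For small $Q$ this gives $N\le C\nu^{3/4}$. $\square$

### 3.4. Correction of the profiles

We now pass from the rate $\nu^{3/4}$ to the bound required in (3.11). The averages of $z$ and $S$ over field lines will be absorbed into the profiles. The remaining parts are smaller in weak norms, because (3.1) controls their derivatives along the field.

**Proposition 3.3.** *For $|Q|$ and $\nu$ small, every steady solution admits an admissible pair $(K,F)$ with*

$$
|K,F|\le C\big(|Q|+\nu^{3/16}\big),\qquad[z,S]\le C\big(|Q|\nu+\nu^{21/20}\big).
$$

*Proof.* Put $\theta=\psi_s-\psi_e$, $w=\omega_s-\omega_e$ and $d=\nu^{3/8}$. Let $z_0$ and $S_0$ be the quantities $z$ and $S$ of the steady solution for the pair $(K_e,F_e)$. By Proposition 3.2 and (3.5),

$$
\|\theta\|_{H^2}+\|w\|+\|z_0\|_{H^2}+\|S_0\|\le C\nu^{3/4}.\tag{3.12}
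$$

We shall use the Gagliardo–Nirenberg inequality $\|\nabla\rho\|_{5/2}\le C\|\rho\|^{2/5}\|\rho\|_{H^2}^{3/5}$ in the following form:

$$
\|\rho\|\le C\nu^{3/2},\quad\|\rho\|_{H^2}\le C\nu^{3/4}\quad\Longrightarrow\quad\|\nabla\rho\|_{5/2}\le C\nu^{21/20}.\tag{3.13}
$$

**Step 1: the profile $K$.** The second equation of (3.1) gives

$$
\{\psi_e,z_0\}=-\kappa j_e-\kappa\Delta\theta-\{\theta,z_0\}.
$$

By (3.12), the last two terms are $O(\nu^{3/2})$ in $L^2$. Therefore (2.5) yields

$$
\|z_0-a(\psi_e)-\nu\chi_1\|\le C\nu^{3/2},\qquad a(\psi_e):=\mathsf Pz_0 .\tag{3.14}
$$

Here $a\in H_0^2(0,1)$ and $\|a\|_{H^2}\le C\nu^{3/4}$.

Cut $a$ off within distance $2d$ of the endpoints, and mollify at scale $d$ with an even kernel. By Hardy's inequality, the resulting function $a_d\in C_c^\infty(0,1)$ satisfies

$$
\|a-a_d\|_{L^2}\le Cd^2\nu^{3/4}=C\nu^{3/2},\qquad\|a_d\|_{H^2}\le C\nu^{3/4},\qquad\|a_d\|_{C^3}\le Cd^{-3/2}\nu^{3/4}=C\nu^{3/16}.
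$$

Set $K=K_e+a_d$. Then $z=z_0-a_d(\psi_s)$, which we write as $z=\nu\chi_1+\rho$. We have

$$
\|a_d(\psi_s)-a_d(\psi_e)\|\le\|a_d'\|_\infty\|\theta\|\le C\nu^{3/2},
$$

so (3.14) gives $\|\rho\|\le C\nu^{3/2}$. By (3.12), and by (3.4) applied to $a_d$, we also have $\|\rho\|_{H^2}\le C\nu^{3/4}$. Now (3.13) gives

$$
\|\nabla z\|_{5/2}\le C\big(|Q|\nu+\nu^{21/20}\big).\tag{3.15}
$$

**Step 2: the profile $F$.** Let $S_1=S_0-a_d'(\psi_s)\omega_s$. This is the quantity $S$ for the pair $(K,F_e)$, and $\|S_1\|\le C\nu^{3/4}$. The first equation of (3.1) gives

$$
\{\psi_e,S_1\}=\nu\big(\{\chi_1,\omega_e\}-\Delta\omega_e\big)+\{\rho,\omega_e\}+\{z,w\}-\{\theta,S_1\}-\nu\Delta w .
$$

Integration by parts shows that $\|\{f,g\}\|_{H^{-2}}\le C\|f\|_{H^2}\|g\|$. Hence the last four terms are $O(\nu^{3/2})$ in $H^{-2}$. By (2.5),

$$
\|S_1-e(\psi_e)-\nu\chi_2\|_{H^{-2}}\le C\nu^{3/2},\qquad e(\psi_e):=\mathsf PS_1,\tag{3.16}
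$$

where $\|e\|_{L^2(0,1)}\le C\nu^{3/4}$.

Extend $e$ by zero, and let $e_d$ be its mollification at scale $d$ with an even kernel. Then

$$
\|e_d\|_{C^1}\le C\nu^{3/16},\qquad\|e_d'\|_{L^2}\le C\nu^{3/8},\qquad\|e_d''\|_{L^\infty}\le C\nu^{-3/16}.
$$

For $\zeta\in H_0^2$, the function $\oint\zeta$ lies in $H_0^2(0,1)$, so its extension by zero lies in $H^2(\mathbb R)$. Moving the mollifier onto this function gives

$$
\|(e-e_d)(\psi_e)\|_{H^{-2}}\le Cd^2\nu^{3/4}=C\nu^{3/2}.
$$

Together with (3.16), this shows that $\sigma:=S_1-e_d(\psi_e)-\nu\chi_2$ satisfies

$$
\|\sigma\|_{H^{-2}}\le C\nu^{3/2},\qquad\|\sigma\|\le C\nu^{3/4}.
$$

Solve $\Delta^2\gamma=\sigma$ with $\gamma\in H_0^2$. By elliptic regularity, $\Delta\gamma$ satisfies the hypotheses of (3.13). Therefore

$$
\|\sigma\|_{W^{-1,5/2}}\le\|\nabla\Delta\gamma\|_{5/2}\le C\nu^{21/20}.
$$

Set $F=F_e+e_d$. Then $S=\nu\chi_2+\sigma-\big(e_d(\psi_s)-e_d(\psi_e)\big)$. By Taylor's formula,

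$$
\|e_d(\psi_s)-e_d(\psi_e)\|\le C\|e_d'\|_{L^2}\|\theta\|_\infty+C\|e_d''\|_{L^\infty}\|\theta\|_\infty^2\le C\nu^{9/8}.
$$

Since $L^2\subset W^{-1,5/2}$, we conclude that $\|S\|_{W^{-1,5/2}}\le C(|Q|\nu+\nu^{21/20})$. With (3.15) and the bounds on $a_d$ and $e_d$, this proves the proposition. $\square$

### 3.5. Proof of Theorem 1.1

Let $(\phi_s,\psi_s)$ be a steady solution given by Lemma 3.3, and let $\delta_0$ be as in Proposition 3.1.

By Proposition 3.3, there are $\nu_1,Q_1>0$ such that (3.11) holds whenever $\nu\le\nu_1$ and $|Q|\le Q_1$.

For $\nu\ge\nu_1$, use the pair $(QK_0,0)$ instead. The proof of Lemma 3.3 gives $|K,F|+[z,S]\le C|Q|$. So (3.11) holds for $|Q|\le Q_0$, provided $Q_0\le Q_1$ is chosen with $CQ_0\le\delta_0\min(1,\nu_1)$.

Proposition 3.1 now gives (ii) for every $\nu>0$. Applying (ii) to a second steady solution proves the uniqueness in (i). Part (iii) is Proposition 3.2. $\square$

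## Appendix A. A uniform bound for the flux function

**Lemma A.1.** *Every weak solution satisfies $-\frac18\le\psi(t)\le\frac98$ for $t\ge C\kappa^{-1}\log(2+\|\psi(0)\|)$, where $C$ depends only on $\Omega$. If these inequalities hold initially, they hold for all $t\ge0$.*

*Proof.* This is Nash's argument [16]. Let $\rho$ be $(\psi-1)_+$ or $(-\psi)_+$; it vanishes on the boundary. Since $u$ is solenoidal, for $p\ge1$,

$$
\frac d{dt}\|\rho^p\|^2\le-2\kappa\|\nabla\rho^p\|^2 .
$$

Thus $\|\rho\|_p$ is nonincreasing for $2\le p\le\infty$, which proves the last assertion. Poincaré's inequality also gives $\|\rho(t)\|\le e^{-c\kappa t}\|\rho(0)\|$.

Nash's inequality $\|f\|^2\le C\|f\|_1\|\nabla f\|$, applied to $f=\rho^p$, gives

$$
\|\rho(t+\tau)\|_{2p}\le(C/\kappa\tau)^{1/(2p)}\|\rho(t)\|_p\qquad(p\ge2).
$$

Iterating with $p=2^n$ and $\tau=2^{-n}/\kappa$, $n\ge1$, we obtain $\|\rho(t+1/\kappa)\|_\infty\le C\|\rho(t)\|$. The lemma follows. $\square$

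## Appendix B. Plane Poiseuille flow

### B.1. Proof of Theorem 1.2(i)

Extend $U(y)=6Qy(1-y)$ to an odd $2$-periodic function. Then $U\in W^{2,\infty}(\mathbb R)$, with

$$
|U|\le A,\qquad|U'|\le4A,\qquad|U''|\le8A .
$$

Take $K(s)=\int_0^sU$ and $F=-UU'$. For the steady solution $(\bar\phi,\bar\psi)=(K(y),y)$ we have $\bar z=\bar S=0$. Lemma 3.1, with $\zeta_*=\sigma_*=0$, becomes

$$
\frac{d\mathcal L}{dt}=-\int\big(\nu w\Delta z+\kappa jS\big),\qquad j=\Delta\theta .
$$

In the flat channel, for every period $L$,

$$
\|\nabla^2\theta\|=\|j\|,\qquad\pi^2\|\theta\|\le\pi\|\nabla\theta\|\le\|j\|,\qquad\pi\|\nabla\varphi\|\le\|w\| .
$$

For $t\ge t_0$ we have $\|\theta\|_\infty\le\frac98$, so (3.7) gives $\|\nabla\theta\|_4^2\le\frac{27}8\|j\|$. Formulas (3.8) and (3.9) then yield

$$
\|\Delta z-w\|\le A\Big(1+\frac8{\pi^2}+\frac8\pi+\frac{27}2\Big)\|j\|\le18A\|j\|,
$$

$$
S-j=-U(\psi)\big(w+U'(y)-U'(\psi)\big),\qquad\|S-j\|\le A\|w\|+\frac{8A^2}{\pi^2}\|j\| .
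$$

Condition (1.6) says that $A(18\nu+\kappa)\le\frac32\sqrt{\nu\kappa}$. It implies $A<0.18$, and hence $8A^2/\pi^2<0.03$. Therefore

$$
\frac{d\mathcal L}{dt}\le-\nu\|w\|^2-0.97\,\kappa\|j\|^2+\tfrac32\sqrt{\nu\kappa}\,\|w\|\|j\|\le-\tfrac15\big(\nu\|w\|^2+\kappa\|j\|^2\big).
$$

In (3.10), the first term is at most $(1+4/\pi)AE$ in absolute value. The other two integrands add up to

$$
\int_y^\psi U(s)\big(U'(y)-U'(s)\big)\,ds,
$$

which is bounded by $4A^2\theta^2$. Thus $|\mathcal L-E|\le0.44\,E$, and

$$
\frac{d\mathcal L}{dt}\le-\frac{4\pi^2}{15}\min(\nu,\kappa)\,\mathcal L\le-2\min(\nu,\kappa)\,\mathcal L .
$$

This proves (i). $\square$

### B.2. Proof of Theorem 1.2(ii)

By reflection we may assume $Q>0$. Let $U_1=4y(1-y)$. Grenier, Guo and Nguyen [10] proved that there are a Reynolds number $R_1$ and a wave number $\alpha>0$ for which the Navier–Stokes operator $\mathcal O$, linearized at $U_1e_1$ with viscosity $1/R_1$, has an eigenvalue $\lambda_0$ with $\operatorname{Re}\lambda_0>0$ on the Fourier mode $e^{i\alpha x}$.

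Put $L_1=2\pi/\alpha$ and work on this mode. Measure time in units of $1/A$, and set $\vartheta=A\theta$. The linearized MHD eigenvalue problem for $v=\nabla^\perp\varphi$ and $\vartheta$ is

$$
\lambda v=\mathcal Ov+\tau\,i\alpha\nabla^\perp\vartheta,\qquad
\lambda\vartheta+i\alpha U_1\vartheta+v_2=(R_1\mathrm{Pm})^{-1}\Delta\vartheta,\tag{B.1}
$$

with $\tau=A^{-2}$. The corresponding operator on solenoidal $L^2$ fields times $H_0^1$ has compact resolvent, and the term containing $\tau$ is a bounded perturbation.

Choose a circle around $\lambda_0$ that lies in the right half plane and in the resolvent set of $\mathcal O$. Let $M_1$ bound the resolvent of $\mathcal O$ on it. For $\lambda$ on this circle, testing the second equation of (B.1) with $\vartheta$ gives

$$
\|\nabla\vartheta\|\le\pi^{-1}R_1\mathrm{Pm}\,\|v\| .
$$

The first equation then gives $\|v\|\le\pi^{-1}M_1\alpha R_1\mathrm{Pm}\,\tau\,\|v\|$.

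Choose $C_1$ with $C_1^2>M_1\alpha R_1/\pi$. If $A\ge C_1\sqrt{\mathrm{Pm}}$, there is no eigenvalue on the circle for any $\tau\in[0,A^{-2}]$. The rank of the Riesz projection is therefore constant in $\tau$. It is positive at $\tau=0$, where the system is triangular. Hence (B.1) has an eigenvalue with positive real part at $\tau=A^{-2}$. $\square$
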